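\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\cb}{\mathrm{cb}}

\title{Cosystolic expansion of KMS complexes and $p$-adic building quotients in the top degree}
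\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Local-to-global theorems show that the codimension-one skeleton of a KMS complex of classical type, or of a finite quotient of an affine building, is a cosystolic expander when the residue field $\F_q$ is large. They give no expansion in the top degree, which is the step needed to pass from the skeleton to the complex itself. Lubotzky conjectured that quotients of higher rank buildings expand in this degree too.

We prove top-degree expansion in every dimension $n\ge2$ and every untwisted affine type other than $\widetilde A_2$, for large $q$. The result covers congruence KMS complexes, and quotients of buildings over local fields that have positive characteristic or are sufficiently ramified. For $n=2$ it covers all $p$-adic fields of large degree, and all finite or Abelian coefficient groups. For $n\ge3$ the coefficients are vector spaces over $\F_p$, where $p$ is the residue characteristic. As an application, we obtain bounded degree $\F_2$-coboundary expanders that are covered by a single two-dimensional building.

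The proof evaluates a cochain on large flat simplices. A local argument shows that many of them detect its failure to be a cocycle, and a global dimension count with low degree polynomials shows that few of them do.
\end{abstract}

\section{Introduction}

Cosystolic expansion is an isoperimetric inequality for cochains: a cochain with small coboundary must be close to a cocycle. The standard way to establish it for a complex of bounded degree is the local-to-global method of Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK}, developed further in \cite{KM,DD}. To correct a $j$-cochain $\phi$, this method uses the equation $d(d\phi)=0$ on the faces of dimension $j+2$. In an $n$-dimensional complex it therefore stops at $j=n-2$, and its conclusion concerns only the $(n-1)$-skeleton.

In the remaining degree $j=n-1$ no local equation constrains $d\phi$. For example, in a quotient of an affine building, every $n$-cochain is a coboundary on each contractible piece. One has to prove that a sparse $n$-cochain is not a coboundary globally, unless it is the coboundary of a sparse cochain. Lubotzky conjectured that quotients of higher rank Bruhat--Tits buildings are cosystolic expanders without passing to a skeleton \cite[Section 3]{Lub18}; see also \cite[Conjecture 3.2.4]{Lub14}. The same question arises for the KMS complexes, whose skeletons were treated by Oppenheim and Valentiner-Branth \cite{OV}. We answer both questions positively in a wide range of cases.

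\subsection{KMS complexes and quotients of buildings}

Throughout, $\Phi$ is a reduced irreducible root system of rank $n\ge2$, \emph{not of type $A_2$}. Thus its extended Dynkin diagram $\widetilde\Phi$ has two non-adjacent nodes. Let $\mathbf G$ be the split simply connected group of type $\Phi$, and let $q$ be a power of a prime $p$.

The $n+1$ root groups of the negative simple affine roots generate a subgroup $U$ of $\mathbf G(\F_q[\pi^{-1}])$. It is a quotient of the Kac--Moody--Steinberg group of type $\widetilde\Phi$. Each proper subfamily of these root groups generates a finite subgroup, called a local group. Suppose that a finite quotient of $U$ is injective on the local groups and preserves their intersections. Its coset complex with respect to the maximal local groups is what we call a \emph{KMS complex of type $\widetilde\Phi$ over $\F_q$}. These complexes were introduced by Grave de Peralta and Valentiner-Branth \cite{GV}, who obtained infinite families of them from congruence quotients.

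Let $F$ be a non-Archimedean local field with residue field $\F_q$, and let $\cB$ be the Bruhat--Tits building of $\mathbf G(F)$. A \emph{finite quotient of $\cB$} is a simplicial complex covered by $\cB$ whose deck group is a cocompact lattice in the adjoint group $\mathbf G_{\rm ad}(F)$. Both kinds of complexes have dimension $n$, and their degrees are bounded in terms of $\Phi$ and $q$.

\subsection{Main results}

We call a coefficient group $\A$ \emph{admissible} if
\begin{itemize}
\item $\A$ is a vector space over $\F_p$, or
\item $n=2$ and every finitely generated subgroup of $\A$ is residually finite.
\end{itemize}
For $n=2$, all finite groups and all Abelian groups are admissible. The expansion constants $h^j_\cs$ are recalled in Section \ref{sec:cochains}.

\begin{theorem}\label{thm:kms}
There are constants $q_0,C$, depending only on $\Phi$, with the following property. For every $q\ge q_0$, every KMS complex $X$ of type $\widetilde\Phi$ over $\F_q$ and every admissible group $\A$,
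\[ h^{n-1}_\cs(X;\A)\ge q^{-C}. \]
\end{theorem}

\begin{theorem}\label{thm:building}
There are constants $q_0,C,D$, depending only on $\Phi$, with the following property. Suppose that $q\ge q_0$ and that one of the following holds:
\begin{enumerate}
\item $n=2$ and $F$ is an extension of $\Q_p$ of degree at least $D$;
\item $F$ is an extension of $\Q_p$ with ramification index at least $D$;
\item $F$ has characteristic $p$.
\end{enumerate}
Then $h^{n-1}_\cs(X;\A)\ge q^{-C}$ for every finite quotient $X$ of $\cB$ and every admissible group $\A$.
\end{theorem}

Together with the known results in lower degrees, these theorems remove the need for a skeleton.

\begin{corollary}\label{cor:full}
Let $X$ be as in Theorem \ref{thm:kms} or Theorem \ref{thm:building}, with $q$ sufficiently large in terms of $\Phi$. If $n\ge3$, assume that $q$ is even and, in the KMS case, that $\Phi$ is classical. Then $X$ itself is an $(\varepsilon,\mu)$-cosystolic expander over $\F_2$, with $\varepsilon,\mu>0$ depending only on $\Phi$ and $q$.
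\end{corollary}

In dimension two we can also arrange that the first cohomology vanishes.

\begin{theorem}\label{thm:cob}
Let $F$ be a finite extension of $\Q_p$ whose degree and residue field are sufficiently large, and let $\cB$ be the two-dimensional building of $\Sp_4(F)$. There are $\varepsilon>0$ and finite quotients $X_1,X_2,\dots$ of $\cB$, with injectivity radius tending to infinity, such that each $X_i$ is an $\varepsilon$-coboundary expander over $\F_2$.
\end{theorem}

These complexes are aspherical, and on larger and larger balls they agree with a fixed contractible complex. In this sense they are two-dimensional analogues of expander graphs of large girth.

\subsection{Our contributions}

The closest earlier results are the following.
\begin{itemize}
\item Expansion in degrees at most $n-2$ is proved for quotients of buildings in \cite{KKL,EK,KM,DD}, and for KMS complexes of classical type in \cite{OV}. For $n=2$ this amounts to expansion of the underlying graph.
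\item Chapman and Lubotzky \cite{CL} constructed two-dimensional $\F_2$-coboundary expanders of bounded degree, as skeletons of quotients of buildings of dimension at least three. Bounded degree $\F_2$-coboundary expanders are now known in every dimension \cite{OAIcob}. Theorem \ref{thm:cob} uses the arithmetic argument of \cite{CL}. Its new content is that the building can have dimension two.
\item OpenAI's construction of a hyperbolic group that is not residually finite \cite{OAIrf}, and the construction of a non-sofic one by Sandhu and Thom \cite{ST}, combine polynomial interpolation on lines with a rank bound coming from Cartesian products. Our dimension count is inspired by that combination. Those papers design a two-dimensional complex for the purpose. Here the complex is given, its dimension is arbitrary, and the violated equations may form arbitrary clusters.
\end{itemize}

We do not prove Lubotzky's conjecture in full. The argument does not cover type $\widetilde A_2$, small $q$, the $p$-adic fields outside Theorem \ref{thm:building} (such as $\Q_p$), or coefficients prime to $p$ when $n\ge3$. Our expansion constant also depends on $q$.

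\subsection{Proof idea}

Let $\phi$ be an $(n-1)$-cochain, and call a chamber \emph{bad} if $d\phi$ is nontrivial on it. Suppose that bad chambers exist, that they are rare, and that no change of $\phi$ near one vertex reduces their number. We derive a contradiction by looking at random copies of a simplex $\Delta$, obtained by dilating a chamber by a large constant.

First, a constant proportion of the copies with a bad chamber near their centre have a boundary on which $\phi$ is nontrivial. This uses the heavy faces of \cite{KKL,EK}. The purpose of the dilation is that such copies are evenly distributed over the facets, even when the bad chambers are clustered. By superposing translates of $\phi$ we raise their density to a fixed negative power of $q$.

Second, let $a,b$ be non-adjacent nodes. The vertices of $\Delta$ of types $a$ and $b$ can be moved independently, each in $Q$ ways for a large $Q$. So there are $Q$ times more facets omitting $a$ than faces omitting both $a$ and $b$. We consider a large space of functions $g$ on the former, given by polynomials of low degree, and impose at most two linear conditions at each of the latter. A polynomial of low degree sums to zero over $\F_q$. Using this, we show that the conditions force a constraint on $g$ at many of the facets met by the copies found in the first step. These constraints outnumber the conditions imposed, which is impossible.

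\subsection{Organization}

Section \ref{sec:prelim} puts the two families in a common setting and proves a mixing estimate. Section \ref{sec:dilated} describes the dilated chamber and the polynomial functions attached to it. Sections \ref{sec:lower} and \ref{sec:upper} carry out the two steps above. Section \ref{sec:proofs} deduces the main results.

\section{Preliminaries}\label{sec:prelim}

All implied constants depend only on $\Phi$, and $q$ is always sufficiently large in terms of $\Phi$.

\subsection{Cochains and expansion}\label{sec:cochains}

Let $X$ be a finite pure $n$-dimensional complex. Its $n$-faces are called chambers and its $(n-1)$-faces are called panels. We give $X(j)$ the distribution of a random $j$-face of a uniformly random chamber. The distance between two $j$-cochains is the probability that they differ, and $\|\phi\|$ is the distance from $\phi$ to the trivial cochain. Put
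\[ h^j_\cs(X;\A)=\inf_{\phi\notin Z^j(X;\A)}\frac{\|d\phi\|}{\dist(\phi,Z^j(X;\A))}. \]
For $j=1$ the group may be non-Abelian. In that case $\phi(vu)=\phi(uv)^{-1}$ and $d\phi(uvw)=\phi(uv)\phi(vw)\phi(wu)$.

Replacing the cocycles $Z^j$ by the coboundaries $B^j$ defines $h^j_\cb$, where $B^0$ consists of the constants. The complex is an $\varepsilon$-coboundary expander if $h^j_\cb\ge\varepsilon$ for $0\le j<n$. It is an $(\varepsilon,\mu)$-cosystolic expander if, for $0\le j<n$, we have $h^j_\cs\ge\varepsilon$ and every element of $Z^j\setminus B^j$ has norm at least $\mu$.

\subsection{The building and the opposite complex}

Let $\cO$ be the ring of integers of $F$ and $\pi$ a uniformizer. Put $G=\mathbf G(F)$, with split torus $\mathbf T$ and root groups $x_\alpha$. The affine roots are the functions $\alpha+j$ on the standard apartment, with $\alpha\in\Phi$ and $j\in\Z$. The group $x_\alpha(\pi^j\cO)$ fixes the half-apartment $\alpha+j\ge0$.

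Let $\alpha_i$, for $i\in I=\{0,\dots,n\}$, be the simple affine roots. They bound the standard chamber $C_0$. Let $W$ be the affine Weyl group, with length function $\ell$. For $J\subsetneq I$, let $\Phi_J^+$ be the set of affine roots that are non-negative combinations of the $\alpha_i$ with $i\in J$. The height $\hgt\gamma$ of such a root is the sum of its coefficients. The \emph{$J$-residue} of a chamber is the set of chambers joined to it by galleries with types in $J$.

We work in one of two settings.
\begin{itemize}
\item[(B)] $\Gamma_0$ is a cocompact lattice in $G$, and $\cB'=\cB$.
\item[(K)] $F=\F_q((\pi))$, $\Gamma_0=U$, and $\cB'$ is the union of the $U$-translates of $C_0$.
\end{itemize}
In (K), $\cB'$ is the complex opposite a chamber in the twin building of $\mathbf G(\F_q[\pi,\pi^{-1}])$. We use the following standard consequences of the Birkhoff decomposition; see \cite{Abr} and \cite[Chapter 8]{AB}.

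\begin{fact}\label{fact:twin}
In setting \textup{(K)}, the chambers $wC_0$, for $w\in W$, represent the $U$-orbits of chambers, and the stabilizer of $wC_0$ has order $q^{\ell(w)}$. Each panel of $\cB'$ lies in $q$ chambers of $\cB'$ and in one other chamber of $\cB$. The stabilizers in $U$ of the faces of $C_0$ are the local groups.
\end{fact}

It follows that $U$ is a lattice in $G$. It also follows that the KMS complex of a finite quotient $U/\Gamma$ is $\Gamma\backslash\cB'$, and is covered by $\cB'$.

\subsection{Periodic cochains}

A subset of $G$, or a function or cochain on $G$, $\cB$ or $\cB'$, is \emph{periodic} if it is invariant under a subgroup $\Gamma$ of finite index in $\Gamma_0$. For a periodic set $Y\subseteq G$, let $\mu(Y)$ be the measure of its image in the probability space $\Gamma\backslash G$. This does not depend on $\Gamma$. It is invariant under right translation by $G$ and under left translation by the commensurator of $\Gamma_0$. By Fact \ref{fact:twin}, in both settings
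\begin{equation}\label{eq:core}
\mu\{x:xC_0\subseteq\cB'\}=1-O(q^{-1}).
\end{equation}

Let $\phi$ be a periodic $(n-1)$-cochain on $\cB'$, extended trivially to $\cB$. A chamber is \emph{bad} if it lies in $\cB'$ and $d\phi$ is nontrivial on it. Put
\[ \delta(\phi)=\mu\{x:xC_0\text{ is bad}\}. \]
We call $\phi$ \emph{locally optimal} if, for every vertex $v$, changing $\phi$ on the panels containing $v$ cannot reduce the number of bad chambers containing $v$.

Let $\Sigma$ be a bounded convex union of chambers of the standard apartment. We write $\phi(x\partial\Sigma)$ for the value of $\phi$ on the boundary of $x\Sigma$. For non-Abelian $\A$ this is the product around the boundary, and whether it is trivial does not depend on the base point. Suppose that $\Sigma'\subseteq\Sigma$ is another such union, and that $d\phi$ is trivial on the chambers of $x\Sigma$ outside $x\Sigma'$. Then $\phi(x\partial\Sigma)$ is trivial if and only if $\phi(x\partial\Sigma')$ is.

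\subsection{Mixing}

On periodic functions of chambers we use the inner product $\langle f,f'\rangle=\int f(xC_0)f'(xC_0)\,d\mu(x)$. For $J\subsetneq I$, let $E_J$ be the operator of averaging over $J$-residues. Let $E_I$ be the projection to the constants. Write $J(w)$ for the set of generators occurring in a reduced word for $w\in W$. Proper parabolic subgroups of $W$ are finite, so we can fix $\ell_0$ such that $\ell(w)\ge\ell_0$ implies $J(w)=I$.

The next lemma is a version of the angle argument of \cite{DJ,Kas}.

\begin{lemma}\label{lem:mix}
For all $J,K\subseteq I$ we have $\|E_JE_K-E_{J\cup K}\|=O(q^{-1/2})$. If two chambers $\sigma,\sigma'$ have Weyl distance $w$, then
\[ \int f(x\sigma)f'(x\sigma')\,d\mu(x)=\langle f,A_wf'\rangle \]
for an operator $A_w$ satisfying
\[ \|A_w-E_{J(w)}\|=O(\ell(w)q^{-1/2}),\qquad \|A_w-E_I\|\le q^{-\lfloor\ell(w)/\ell_0\rfloor/3}. \]
\end{lemma}

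\begin{proof}
Residues of rank two are generalized $2$-, $3$-, $4$- or $6$-gons of order $q$. Their known spectra give $\|E_iE_j-E_{\{i,j\}}\|\le\lambda:=2q^{-1/2}$ for $i\ne j$. Put $L_i=1-E_i$. The nonzero spectrum of $L_i+L_j$ lies in $[1-\lambda,2]$, so
\[ L_iL_j+L_jL_i\ge-\lambda(L_i+L_j). \]
For $L=\sum_{i\in J}L_i$ we obtain $L^2\ge(1-n\lambda)L$. The kernel of $L$ is the image of $E_J$. Hence $\|(1-E_J)f\|\le2\|Lf\|$.

Let $\Pi$ be a product of $l$ projections $E_i$ whose set of indices is $J$. The commutator of two such projections has norm at most $2\lambda$, so $\|L_i\Pi\|\le2l\lambda$ for $i\in J$. Since $E_J\Pi=E_J$, we get $\|\Pi-E_J\|=O(l\lambda)$. Approximating $E_J$ and $E_K$ by such products proves the first assertion.

The group $G$ is transitive on pairs of chambers at a given Weyl distance. So, given $x\sigma$, the chamber $x\sigma'$ is the end of a uniformly random gallery without repetitions whose type is a fixed reduced word for $w$. Thus $A_w$ is the product, along this word, of the contractions $((q+1)E_i-1)/q$. Each of them is within $1/q$ of $E_i$, which gives the first bound on $A_w$. For the second, cut the word into blocks of length $\ell_0$. Each block has norm at most $q^{-1/3}$ on the functions of mean zero.
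\end{proof}

\subsection{Transitive spaces of functions}

Let $\cC$ be a space of $\F_q$-valued functions on a finite set $\Omega$. A subset of $\Omega$ is \emph{free} if every function on it extends to an element of $\cC$. The \emph{closure} of a subset $Y$ is the common zero set of the elements of $\cC$ that vanish on $Y$. The following lemma is standard; compare \cite{NW} for polynomials.

\begin{lemma}\label{lem:closure}
Suppose that $\cC$ is invariant under a transitive group of permutations of $\Omega$, and that $\dim\cC\ge c|\Omega|$. Then every $Y\subseteq\Omega$ has a free subset of size at least $c|Y|$, and the closure of $Y$ has size at most $|Y|/c$.
\end{lemma}

\begin{proof}
There is a free set of size $\dim\cC$. A random translate of it meets $Y$ in at least $c|Y|$ points on average. For the second claim, apply the first to the closure of $Y$. The restrictions of $\cC$ to this closure form a space of dimension at most $|Y|$.
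\end{proof}

\section{The dilated chamber}\label{sec:dilated}

\subsection{Constants and subgroups}

Let $r$ be the number of positive roots of $\Phi$ and $h$ its Coxeter number. Fix a multiple $k$ of $60$ with $k\ge(6r+7)\ell_0$, and put
\[ m=4kh,\qquad D=20m^2r,\qquad \delta_1=q^{-r-1}. \]
In setting (B) we assume from now on that $F$ satisfies one of the conditions of Theorem \ref{thm:building} with this $D$. Put
\[ R=\cO/\pi^m\cO,\qquad \fa=\pi^kR,\qquad Q=|\fa|=q^{m-k}. \]
In all our cases, either $n=2$ or $p=0$ in $R$.

Let $\Delta=mC_0$. It is a union of $m^n$ chambers. For an affine root $\gamma=\alpha+j$, put
\[ \hat\gamma=\alpha+mj,\qquad y_\gamma(s)=x_\alpha(\pi^{mj}s). \]
The facet $\Delta_i$ of $\Delta$ is given by $\hat\alpha_i=0$. Let $v_i$ be the opposite vertex of $\Delta$. It is a vertex of $\cB$, because the coefficients of the highest root divide $m$.

Let $z$ be the special vertex at which $\hat\alpha_i(z)=4k$ for all $i\in I$. Then $\hat\gamma(z)=4k\hgt\gamma$ for $\gamma\in\Phi_J^+$. Put $\sigma_*=z+C_0$. A chamber of the standard apartment is \emph{central} if it meets $\sigma_*$. Central chambers lie in the interior of $\Delta$, at gallery distance less than $\ell_0$ from $\sigma_*$.

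Let $B$ be the compact open subgroup generated by $\mathbf T(\cO)$ and the groups $y_\gamma(\cO)$, for all positive affine roots $\gamma$. For $J\subsetneq I$, put
\[ \widetilde N_J=\prod_{\gamma\in\Phi_J^+}y_{-\gamma}(\pi^k\cO),\qquad P_J=\langle\widetilde N_J,B\rangle. \]
By the Chevalley commutator relations, $\widetilde N_J$ is a group, and reducing its coordinates modulo $\pi^m$ gives a finite quotient group $N_J$. For any order on $\Phi_J^+$, the elements of $N_J$ are uniquely of the form $\prod y_{-\gamma}(s_\gamma)$ with $s_\gamma\in\fa$.

\begin{lemma}\label{lem:groups}
The group $B$ fixes $\Delta$ pointwise, and $P_J$ fixes $\bigcap_{i\in J}\Delta_i$ pointwise. We have $P_J\cap P_K=P_{J\cap K}$. For $K\subseteq J$, the inclusion of $\widetilde N_J$ induces a bijection $N_J/N_K\to P_J/P_K$.
\end{lemma}

\begin{proof}
The first assertions hold on generators. Let $\kappa_J(\alpha)$ be the least integer $j$ such that $\alpha+j\ge0$ on the face of $C_0$ where the $\alpha_i$ with $i\in J$ vanish. Put
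\[ \kappa'_J=k\kappa_\emptyset+(m-k)\kappa_J. \]
Then $P_J$ is generated by $\mathbf T(\cO)$ and the groups $x_\alpha(\pi^{\kappa'_J(\alpha)}\cO)$. The function $\kappa'_J$ is concave in the sense of Bruhat and Tits, and $\kappa'_J(\alpha)+\kappa'_J(-\alpha)>0$. By the Iwahori factorization for such functions \cite[Section 6.4]{BT}, every element of $P_J$ is uniquely a product of elements of these negative root groups, of $\mathbf T(\cO)$, and of these positive root groups. This holds for every positive system in $\Phi$ and every order on each of its halves.

Since $\max(\kappa'_J,\kappa'_K)=\kappa'_{J\cap K}$, this gives the claim on intersections. For the last claim, choose a positive system containing the linear parts of $\Phi_J^+$, and put their negatives first. We obtain $P_J=\widetilde N_JB$, and $\widetilde N_J\cap B$ is the kernel of $\widetilde N_J\to N_J$.
\end{proof}

Fix non-adjacent nodes $a,b\in I$, and put
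\[ I_0=I\setminus\{a,b\},\qquad P^a=P_{I\setminus\{a\}},\qquad P^b=P_{I\setminus\{b\}}. \]
Thus $P^a$ fixes $v_a$ and $P^b$ fixes $v_b$. We write $P_i$ and $N_i$ for $P_{\{i\}}$ and $N_{\{i\}}$. Non-adjacency gives
\begin{equation}\label{eq:commute}
N_{\{a,b\}}=N_a\times N_b,\qquad |N_a|=|N_b|=Q.
\end{equation}

\subsection{Moving the centre}

\begin{lemma}\label{lem:far}
Let $\nu=\prod y_{-\gamma}(s_\gamma)\in\widetilde N_J$. Suppose that $\gamma$ has minimal height among the roots with $s_\gamma\ne0$, and that $\val s_\gamma\le2k\hgt\gamma$. Then, for every central chamber $\sigma_0$ and every chamber $\sigma\subseteq\Delta$, the gallery distance from $\sigma_0$ to $\nu\sigma$ is at least $k-\ell_0$. Consequently, for every periodic $\phi$,
\begin{equation}\label{eq:pair}
\bigl|\mu\{x:x\sigma_0\text{ and }x\nu\sigma\text{ are bad}\}-\delta(\phi)^2\bigr|\le\delta_1^2\,\delta(\phi).
\end{equation}
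\end{lemma}

\begin{proof}
Give the Lie algebra of $\mathbf G_{\rm ad}(F)$ the norm with unit ball
\[ \mathfrak t(\cO)\oplus\bigoplus_{\alpha\in\Phi}\pi^{-\alpha(z)}\cO e_\alpha. \]
The stabilizer of $z$ acts by isometries. Representatives of the reflections in the walls of $\sigma_*$ have norm at most $q^2$. The Bruhat decomposition therefore gives $\|\Ad g\|\le q^{2\dist(\sigma_*,g\sigma_*)}$.

Let $\alpha$ be the linear part of $\gamma$, and choose $H\in\mathfrak t(\cO)$ with $\alpha(H)=1$. By minimality of the height, only the factor $y_{-\gamma}(s_\gamma)$ contributes to the $e_{-\alpha}$-component of $\Ad(\nu)H$. This component has norm $q^{\hat\gamma(z)-\val s_\gamma}\ge q^{2k}$.

Write $\sigma=w\sigma_*$ with $w$ in the normalizer of $\mathbf T$. Since $\Ad w$ preserves $\mathfrak t(\cO)$, we get $\|\Ad(\nu w)\|\ge q^{2k}$. Hence $\dist(\sigma_*,\nu\sigma)\ge k$. Finally, $k-\ell_0\ge6(r+1)\ell_0$, so Lemma \ref{lem:mix} gives \eqref{eq:pair}.
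\end{proof}

Let $[t]\in\cO$ be the Teichm\"uller representative of $t\in\F_q$. For $i\in I_0$, put $u_i(t)=y_{-\alpha_i}(\pi^k[t])$. Define
\[ S=\Bigl\{\prod_{\gamma\in\Phi_{I_0}^+}y_{-\gamma}\bigl(\pi^{k\hgt\gamma}[t_\gamma]\bigr):t_\gamma\in\F_q\Bigr\}\subseteq N_{I_0}. \]
Then $1\in S$ and $|S|\le q^r$. Lemma \ref{lem:far} applies to every element of $S\setminus\{1\}$.

\begin{lemma}\label{lem:S}
For each $i\in I_0$, the set $S$ is a disjoint union of sets of the form $\{s\,u_i(t):t\in\F_q\}$.
\end{lemma}

\begin{proof}
If $n=2$, then $I_0=\{i\}$ and $S=u_i(\F_q)$. Otherwise $p=0$ in $R$, so the Teichm\"uller representatives form a subfield of $R$. The commutator relations then show that $S$ is a group, and $u_i(\F_q)$ is a subgroup of it.
\end{proof}

\subsection{Functions of low degree}

\begin{definition}
Let $(J,K)$ be one of the pairs $(I\setminus\{a\},\{b\})$, $(I\setminus\{b\},\{a\})$ and $(I_0,\emptyset)$. A function $f:P_J/P_K\to\F_q$ has \emph{low degree} if, for all $x\in P_J$ and $i\in I_0$, the function $t\mapsto f(xu_i(t))$ is a polynomial of degree at most $q/4$. We denote the three spaces of such functions by $\cC^a$, $\cC^b$ and $\cC^0$, respectively.
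\end{definition}

Each of these spaces is invariant under left translation by the corresponding $P_J$.

\begin{lemma}\label{lem:rate}
Each of the three spaces has dimension at least $q^{-1/10}|P_J/P_K|$.
\end{lemma}

\begin{proof}
We first determine how $B$ acts on $P_i/B\cong\fa$, where $s$ corresponds to $y_{-\alpha_i}(s)B$. The torus acts by multiplication by units. For $u\in\cO$, the element $y_{\alpha_i}(u)$ acts by $s\mapsto s/(1\pm us)$, by a computation in $\operatorname{SL}_2$. This also covers the roots $\alpha_i+j$ with $j\ge1$. The groups $y_{-\alpha_i+j}(\cO)$ with $j\ge1$ act trivially. So does $y_\gamma(\cO)$ for any other positive affine root $\gamma$, since its commutator with $y_{-\alpha_i}(s)$ involves only positive affine roots. Hence every element of $B$ acts by
\[ s\mapsto\frac{u_1s}{1+u_2s},\qquad u_1\in\cO^\times,\quad u_2\in\cO. \]
On $\fa$ this is a polynomial of degree less than $m$, because $s^m=0$.

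Order $\Phi_J^+$ with the root in $\Phi_K^+$, if there is one, last. The other coordinates $s_\gamma\in\fa$ parametrize $P_J/P_K$. Write $x\in P_J$ as $\nu\xi$, with $\nu\in\widetilde N_J$ and $\xi\in B$. Then $xu_i(t)B=\nu y_{-\alpha_i}(s')B$, where $s'$ is a polynomial in $[t]$ over $R$ of degree less than $m$. By the commutator relations, the coordinate $s_\gamma$ of this point is a polynomial in $s'$. Its degree is at most the coefficient of $\alpha_i$ in $\gamma$, which is at most $6$. So $s_\gamma$ is a polynomial in $[t]$ over $R$ of degree at most $6m$.

Next we describe elements of $R$ by digits in $\F_q$. If $F$ has characteristic $p$, the digits are the coefficients of the powers of $\pi$, and we put $j=0$. Otherwise, let $e$ be the ramification index and put $j=\lceil m/e\rceil-1$. The ring $\cO$ is free over the Witt vectors of $\F_q$, with basis $1,\pi,\dots,\pi^{e-1}$. Accordingly, $R$ is a direct sum of modules of Witt vectors of length at most $j+1$, and the digits are their Witt coordinates.

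In both cases, $\fa$ is parametrized by $m-k$ of the digits. The $l$-th Witt addition polynomial is homogeneous of weight $p^l$ when the coordinates of index $l'$ have weight $p^{l'}$. Multiplication by $[t]$ multiplies the coordinate of index $l'$ by $t^{p^{l'}}$. It follows that each digit of each coordinate of $xu_i(t)P_K$ is a polynomial in $t$ of degree at most $6mp^j$.

The digits identify $P_J/P_K$ with $\F_q^N$ for some $N\le mr$. Consider the monomials in these digits with all exponents at most $q/(24m^2rp^j)$. They have low degree, and they are linearly independent functions. Their number, divided by $q^N$, is at least
\[ (24m^2r)^{-mr}\,p^{-jmr}. \]
If $j>0$, then $j\le m/e$ and $q=p^{[F:\Q_p]/e}$, so $p^{jmr}\le q^{m^2r/D}=q^{1/20}$. The lemma follows for large $q$.
\end{proof}

Fix one of the three pairs $(J,K)$, and let $Y\subseteq G$ be periodic and right $P_K$-invariant. Let $\overline Y$ be the set of $x\in G$ for which the identity coset lies in the closure of $\{\nu P_K:\nu\in P_J,\ x\nu\in Y\}$. Then $\overline Y$ is right $P_K$-invariant. By translation invariance, its intersection with any coset $xP_J$ is the closure of the intersection of $Y$ with that coset. Lemmas \ref{lem:closure} and \ref{lem:rate} give
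\begin{equation}\label{eq:closure}
\mu(\overline Y)\le q^{1/10}\mu(Y).
\end{equation}

\section{Detecting bad chambers on the boundary}\label{sec:lower}

For a periodic cochain $\phi$ and a central chamber $\sigma_0$, put $\beta(x)=\phi(x\partial\Delta)$ and
\[ T(\phi,\sigma_0)=\{x\in G:\ x\Delta\subseteq\cB',\ x\sigma_0\text{ is bad},\ \beta(x)\text{ is nontrivial}\}. \]

\begin{proposition}\label{prop:lower}
There is $c_0>0$, depending only on $\Phi$, with the following property. If $\phi$ is periodic and locally optimal, and $0<\delta(\phi)\le\delta_1$, then $\mu(T(\phi,\sigma_0))\ge c_0\delta(\phi)$ for some central chamber $\sigma_0$.
\end{proposition}

\begin{proof}
Put $\delta=\delta(\phi)$ and $\eta_j=(4m^n)^{-j}$. For $J\ne I$, call a $J$-residue \emph{heavy} if the proportion of bad chambers in it is at least $\eta_{|J|}$. A bad chamber is a heavy $\emptyset$-residue, so it lies in a maximal heavy residue. Hence there is a type $J$ for which the union $H$ of the maximal heavy residues of type $J$ has density $\mu_H\ge2^{-n-1}\delta$.

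Let $\Sigma$ be the union of the chambers of the standard apartment that lie in the $J$-residue of $\sigma_*$. We condition on $x\sigma_*\in H$ and estimate three probabilities.

\emph{The value $\phi(x\partial\Sigma)$ is nontrivial with probability at least $\eta_{|J|}$.} Fix $C=x\sigma_*$, with $J$-residue $\mathcal R$. A chamber of $\mathcal R$ that is not opposite $C$ has a panel whose other chambers all lie in $\mathcal R$ and are farther from $C$. Go through these chambers in order of distance from $C$. For each, change $\phi$ on that panel so that the coboundary becomes trivial on the chamber.

For the resulting cochain $\phi'$, every chamber of $\mathcal R$ on which $d\phi'$ is nontrivial is opposite $C$. All changed panels contain a common vertex, and no chamber outside $\mathcal R$ is affected. By local optimality, there are at least $\eta_{|J|}|\mathcal R|$ such opposite chambers. Now $x\Sigma$ is the apartment of $\mathcal R$ determined by $C$ and a uniformly random opposite chamber $C'$. Its boundary was not changed. So $\phi(x\partial\Sigma)$ is nontrivial exactly when $d\phi'(C')$ is.

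\emph{We have $x\Delta\not\subseteq\cB'$ with probability $O(q^{-1})$.} A random gallery of bounded length starting in $\cB'$ leaves $\cB'$ with probability $O(q^{-1})$, by Fact \ref{fact:twin}. A heavy residue contains a chamber of $\cB'$, so all but a proportion $O(q^{-1})$ of its chambers lie in $\cB'$. Now apply the gallery estimate from $x\sigma_*$ to each chamber of $x\Delta$.

\emph{If $\sigma\subseteq\Delta$ is a chamber outside $\Sigma$, then $x\sigma$ is bad with probability at most $\eta_{|J|+1}+O(q^{-1/2})$.} Let $w$ be the Weyl distance from $\sigma_*$ to $\sigma$. Then $J'=J\cup J(w)$ strictly contains $J$. Since $E_J1_H=1_H$, Lemma \ref{lem:mix} gives
\[ \langle1_H,A_w1_{\rm bad}\rangle\le\langle1_H,E_{J'}1_{\rm bad}\rangle+O(q^{-1/2})\sqrt{\mu_H\delta}. \]
On $H$ we have $E_{J'}1_{\rm bad}\le\eta_{|J|+1}$. This follows from maximality if $J'\ne I$, and from $\delta\le\delta_1$ if $J'=I$. As $\delta=O(\mu_H)$, the claim follows.

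There are at most $m^n$ chambers $\sigma$, and $m^n\eta_{|J|+1}=\eta_{|J|}/4$. So with conditional probability at least $\eta_{|J|}/2$, the simplex $x\Delta$ lies in $\cB'$, its bad chambers lie in $x\Sigma$, and $\phi(x\partial\Sigma)$ is nontrivial. On this event $\beta(x)$ is nontrivial and some chamber of $x\Sigma$ is bad. The chambers of $\Sigma$ are central, so we may take $c_0=2^{-n-2}m^{-n}\eta_n$.
\end{proof}

The density $\delta(\phi)$ may be arbitrarily small. We raise it by superposing translates.

\begin{lemma}\label{lem:amplify}
Let $\phi$ and $\sigma_0$ be as in Proposition \ref{prop:lower}, with $\phi$ taking values in $\A$. There is a periodic cochain $\phi'$, with values in a finite power of $\A$, such that
\[ \delta(\phi')\le\delta_1,\qquad \mu(T(\phi',\sigma_0))\ge c_0\delta_1/4. \]
\end{lemma}

\begin{proof}
Put $T=T(\phi,\sigma_0)$. Let $\Lambda$ be the group $U$ in setting (K), and the commensurator of $\Gamma_0$ in setting (B). It preserves $\cB'$ and periodicity. We claim that for every periodic set of chambers of $\cB'$ of density at most $\delta_1$ there is $g\in\Lambda$ with
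\[ \mu(gT\cap Y)\le\mu(T)/2, \]
where $Y$ is the set of $x$ for which $x\sigma_0$ belongs to the given set.

In (K), the group $U$ is transitive on the chambers of $\cB'$. By \eqref{eq:core}, the average of $\mu(gT\cap Y)$ over a suitable finite quotient of $U$ is at most $2\delta_1\mu(T)$.

In (B), the lattice $\Gamma_0$ is arithmetic and its commensurator is dense in $G$, since $G$ has rank at least two \cite[Chapter IX]{Mar}, \cite{Ven}. The group $\Lambda$ acts unitarily on the $L^2(\mu)$-completion of the space of periodic functions on $G$. An invariant vector is in particular $\Gamma_0$-invariant, so it lies in $L^2(\Gamma_0\backslash G)$. By density of $\Lambda$ it is constant. The shortest vector in the closed convex hull of the orbit of $1_T$ is invariant, so it is the constant $\mu(T)$. Hence $\inf_g\mu(gT\cap Y)\le\delta_1\mu(T)$. This proves the claim.

Let $M=\lfloor\delta_1/\delta(\phi)\rfloor$. Choose $g_1,\dots,g_M$ successively, applying the claim to the union of the bad chambers of the translates already chosen. Put $\phi'=(g_1\phi,\dots,g_M\phi)$. Then $\delta(\phi')\le M\delta(\phi)\le\delta_1$. The set $T(\phi',\sigma_0)$ contains every $g_iT$, so its measure is at least $M\mu(T)/2\ge c_0\delta_1/4$.
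\end{proof}

\section{The dimension count}\label{sec:upper}

This section contains the global part of the argument. It does not use local optimality.

\begin{proposition}\label{prop:upper}
Let $\phi$ be a periodic cochain with values in an admissible group, and suppose that $\delta(\phi)\le\delta_1$. Then, for every central chamber $\sigma_0$,
\[ \mu(T(\phi,\sigma_0))=O(q^{-1/10})\,\delta_1. \]
\end{proposition}

Put $T=T(\phi,\sigma_0)$ and $\delta=\delta(\phi)$. Choose a normal subgroup $\Gamma$ of finite index in $\Gamma_0$ that preserves $\phi$, and whose nontrivial elements move every vertex of $\cB'$ by more than twice the diameter of $\Delta$. This is possible because $\Gamma_0$ acts properly and cocompactly on $\cB'$ and, being finitely generated and linear, is residually finite.

Call $x\in G$ \emph{clean} if $x\Delta$ lies in $\cB'$ and contains no bad chamber. If $x$ is clean, then $\beta(x)$ is trivial. By \eqref{eq:core}, the elements that are not clean have measure $O(q^{-1})$. In the next two subsections we find many $x\in T$ that can be separated, by functions of low degree, from the other elements that are not clean.

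\subsection{Discarding exceptional elements}

For $i\in\{a,b\}$, let $\lambda_i(x)$ be the proportion of cosets $yB\subseteq xP_i$ for which $y\sigma_0$ is bad. Let $T_1$ be the set of $x\in T$ satisfying the following conditions.
\begin{enumerate}
\item[(i)] $\lambda_a(x)\le2\delta_1$ and $\lambda_b(x)\le2\delta_1$.
\item[(ii)] For $s\in S\setminus\{1\}$, the simplex $xs\Delta$ contains no bad chamber.
\item[(iii)] There is $f_1\in\cC^0$ with $f_1(1)\ne0$, such that $f_1(\nu)=0$ whenever $\nu\in P_{I_0}$ and $x\nu\Delta\not\subseteq\cB'$.
\end{enumerate}
By (i), if a periodic set $Z$ is right invariant under $P_a$ or under $P_b$, then
\begin{equation}\label{eq:light}
\mu(T_1\cap Z)\le2\delta_1\mu(Z).
\end{equation}

\begin{lemma}\label{lem:T1}
We have $\mu(T\setminus T_1)=O(q^{-9/10})\delta_1$.
\end{lemma}

\begin{proof}
The variance of $\lambda_i$ is the average over $s\in\fa$ of
\[ \mu\{x:x\sigma_0\text{ and }xy_{-\alpha_i}(s)\sigma_0\text{ are bad}\}-\delta^2. \]
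All but a proportion $q^{-k}\le\delta_1^2$ of the elements $s$ have valuation at most $2k$. By \eqref{eq:pair}, the variance is at most $2\delta_1^3$. Where $\lambda_i>2\delta_1$, we have $\lambda_i\le2(\lambda_i-\delta)^2/\delta_1$. So (i) fails on a subset of $T$ of measure at most $8\delta_1^2$.

By \eqref{eq:pair} and a union bound, (ii) fails on a subset of $T$ of measure at most $2q^rm^n\delta_1^2=O(q^{-1})\delta_1$.

Condition (iii) holds with $f_1=1$ in setting (B). In (K), it fails only on the closure $\overline Y$, for $\cC^0$, of $Y=\{x:x\Delta\not\subseteq\cB'\}$. By \eqref{eq:core} and \eqref{eq:closure}, $\mu(\overline Y)=O(q^{-9/10})$. The set $\overline Y$ is left $U$-invariant. Hence its conditional measure, given that $x\sigma_0$ is a specified chamber of $\cB'$, does not depend on that chamber. It follows that $\mu(T\cap\overline Y)\le2\delta\mu(\overline Y)$.
\end{proof}

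\subsection{Random sampling}

Put $\rho=q^{1/5}/Q$. There are finitely many $\Gamma$-orbits of cosets $xP^b$ with $xv_b\in\cB'$. Select each independently with probability $\rho$. Call $x$ \emph{active} if $xP^b$ belongs to a selected orbit. Let $T_2$ be the set of active $x\in T_1$ that also satisfy the following condition.
\begin{enumerate}
\item[(iv)] There is $f_2\in\cC^a$ with $f_2(1)\ne0$, such that $f_2(\nu)=0$ whenever $\nu\in P^a\setminus P_{I_0}$ and $x\nu$ is active and not clean.
\end{enumerate}

\begin{lemma}\label{lem:T2}
We have $\mathbb E\,\mu(T_2)\ge\rho\bigl(\mu(T_1)-O(q^{-7/10})\delta_1\bigr)$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the cosets $xP_b$ that contain an element which is active and not clean. Since $[P_b:B]=Q$, we have $\mathbb E\,\mu(Y)\le Q\rho\cdot O(q^{-1})=O(q^{-4/5})$. By \eqref{eq:closure}, its closure for $\cC^a$ satisfies $\mathbb E\,\mu(\overline Y)=O(q^{-7/10})$. If (iv) fails at $x$, then $x\in\overline Y$.

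Fix $x\in T_1$ and $\nu\in P^a$. The vertices $xv_b$ and $x\nu v_b$ are both within the diameter of $\Delta$ from $xv_a$. By the choice of $\Gamma$, the cosets $xP^b$ and $x\nu P^b$ lie in the same $\Gamma$-orbit only if they are equal. This happens only for $\nu\in P^a\cap P^b=P_{I_0}$. Hence condition (iv) is independent of the event that $x$ is active, and
\[ \Pr(x\in T_2)\ge\rho\bigl(1-\Pr(x\in\overline Y)\bigr). \]
Integrate over $T_1$ and apply \eqref{eq:light} to $\overline Y$.
\end{proof}

\subsection{Counting linear conditions}

\begin{lemma}\label{lem:count}
For every outcome of the sampling, $\mu(T_2)\le8q^{1/10}\delta_1/Q$.
\end{lemma}

\begin{proof}
Normalize the Haar measure so that $\Gamma\backslash G$ has volume one, and let $\omega$ be the volume of $B$. If $x\Delta\subseteq\cB'$, then the coset $xP_J$ has trivial stabilizer in $\Gamma$. Its image in $\Gamma\backslash G$ therefore has measure $|N_J|\omega$.

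Let $M$ be the number of $\Gamma$-orbits of cosets $xP_{\{a,b\}}$ with $x\Delta\subseteq\cB'$. Let $\cT$ be the set of $\Gamma$-orbits of cosets $xP_a$ with $x\in T_2$. By \eqref{eq:commute} and \eqref{eq:light},
\[ M\le\frac1{Q^2\omega},\qquad \mu(T_2)\le2\delta_1Q\omega\,|\cT|. \]
So it suffices to show that $|\cT|\le4q^{1/10}M$.

\medskip\noindent\emph{The global functions.}
Let $V$ be a finite-dimensional $\F_q$-vector space, to be specified below. Let $\cG$ be the space of $\Gamma$-invariant functions $g:G/P_a\to V$ such that
\begin{itemize}
\item $g$ vanishes at the elements that are not active, and
\item for every $x\in G$, the function $\nu\mapsto g(x\nu)$ on $P^b/P_a$ lies in $\cC^b\otimes V$.
\end{itemize}
This is a direct sum of copies of $\cC^b\otimes V$, one for each selected orbit. By Lemmas \ref{lem:closure} and \ref{lem:rate}, there is $\cT'\subseteq\cT$ with $|\cT'|\ge q^{-1/10}|\cT|$ on which the values of $g\in\cG$ can be prescribed arbitrarily. Fix a representative in $T_2$ for each element of $\cT'$. We will prove that $|\cT'|\le4M$.

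\medskip\noindent\emph{The local functions.}
Fix $x\in T_2$, with $f_1$ and $f_2$ as in (iii) and (iv). Identify $P^a/B$ with $N:=N_{I\setminus\{a\}}$. Let $\operatorname{pr}:N\to N_{I_0}$ be the homomorphism that kills the root groups whose root involves $\alpha_b$. Define
\[ f(\nu)=1_S(\operatorname{pr}\nu)\,f_1(\operatorname{pr}\nu)\,f_2(\nu),\qquad \nu\in N. \]
Then $f(1)\ne0$, and $f$ is right $N_b$-invariant. It has two further properties, for every $g\in\cG$.

First, if $\nu\ne1$ and $f(\nu)g(x\nu)\ne0$, then $x\nu$ is clean. For $\nu\notin N_{I_0}$ this follows from (iv), since $x\nu$ is active. For $\nu\in N_{I_0}$ we have $\nu\in S$ and $f_1(\nu)\ne0$, so it follows from (ii) and (iii). In particular, $x\nu\Delta\subseteq\cB'$ whenever $f(\nu)g(x\nu)\ne0$.

Second, for every $i\in I_0$ and $\nu_0\in N$,
\begin{equation}\label{eq:cancel}
\sum_{\nu\in\nu_0N_i}f(\nu)g(x\nu)=0.
\end{equation}
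Indeed, by Lemma \ref{lem:S}, the set $\nu_0N_i\cap\operatorname{pr}^{-1}(S)$ is a disjoint union of sets $\{\nu'u_i(t):t\in\F_q\}$. On each of them, the summand is a polynomial in $t$ of degree at most $3q/4<q-1$. Such a polynomial sums to zero over $\F_q$.

\medskip\noindent\emph{Case 1: $\A$ is a vector space over $\F_p$.}
Take $V=\F_q$. By averaging, there is a linear map $\chi:\A\to\F_p$ such that $\chi\beta$ is nonzero at half or more of the chosen representatives. Splitting $\partial\Delta$ into its facets, write
\[ \chi\beta(y)=\sum_{i\in I}\psi_i(y), \]
where $\psi_i(y)$ is the value of $\chi\phi$ on the oriented facet $y\Delta_i$. By Lemma \ref{lem:groups}, $\psi_i$ is right $P_i$-invariant. Let $\cG_0\subseteq\cG$ be defined by the conditions
\begin{equation}\label{eq:conditions}
\sum_{\nu\in N_b}g(y\nu)=0,\qquad \sum_{\nu\in N_b}\psi_a(y\nu)g(y\nu)=0,\qquad\text{whenever }y\Delta\subseteq\cB'.
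\end{equation}
Both summands are right $P_a$-invariant. By \eqref{eq:commute}, the elements $y\nu$ represent all the $P_a$-cosets in $yP_{\{a,b\}}$, each once. So the conditions depend only on the $\Gamma$-orbit of $yP_{\{a,b\}}$, and $\cG_0$ has codimension at most $2M$.

Let $g\in\cG_0$ and $x\in T_2$. We claim that
\[ \sum_{\nu\in N}f(\nu)\psi_i(x\nu)g(x\nu)=0\qquad\text{for every }i\in I. \]
For $i\in I_0$, split the sum into cosets of $N_i$ and use \eqref{eq:cancel}. For $i=a$ and $i=b$, split it into cosets of $N_b$, on which $f$ and $\psi_b$ are constant. If a coset contains a nonzero term, then \eqref{eq:conditions} applies to it, by the first property of $f$. This proves the claim.

Summing over $i$ gives $\sum_\nu f(\nu)\chi\beta(x\nu)g(x\nu)=0$. Since $\beta$ vanishes at clean elements, only $\nu=1$ contributes. Thus $\chi\beta(x)g(x)=0$. Every $g\in\cG_0$ therefore vanishes on a fixed set of at least $|\cT'|/2$ elements of $\cT'$. These conditions are independent on $\cG$, so $|\cT'|/2\le2M$.

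\medskip\noindent\emph{Case 2: $n=2$, and finitely generated subgroups of $\A$ are residually finite.}
Write $I=\{a,b,c\}$. Let $\psi_b(y)$, $\psi_a(y)$ and $\psi_c(y)$ be the products of $\phi$ along the sides $y[v_a,v_c]$, $y[v_c,v_b]$ and $y[v_a,v_b]$, respectively. Again $\psi_i$ is right $P_i$-invariant, and we may take $\beta=\psi_b\psi_a\psi_c^{-1}$.

Both $\phi$ and $\beta$ take finitely many values. Choose a finite quotient of the group generated by the values of $\phi$ in which the nontrivial values of $\beta$ survive. Let $V$ be its regular representation over $\F_q$. Let $\cG_0\subseteq\cG$ be defined by
\[ \sum_{\nu\in N_b}\psi_a(y\nu)g(y\nu)=0\qquad\text{whenever }y\Delta\subseteq\cB'. \]
As in Case 1, its codimension is at most $M\dim V$.

Let $g\in\cG_0$ and $x\in T_2$. Splitting into cosets of $N_b$ and of $N_c$, respectively, we get
\[ \sum_{\nu\in N}f(\nu)\,(\psi_b\psi_ag)(x\nu)=0,\qquad \sum_{\nu\in N}f(\nu)\,(\psi_cg)(x\nu)=0. \]
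Subtract these equations. All terms with $\nu\ne1$ cancel, leaving
\[ (\beta(x)-1)\psi_c(x)g(x)=0. \]
A nontrivial element fixes a subspace of at most half the dimension of the regular representation. So each element of $\cT'$ contributes at least $(\dim V)/2$ conditions, and these are independent on $\cG$. Hence $|\cT'|/2\le M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Since $\rho Q=q^{1/5}$, Lemmas \ref{lem:T2} and \ref{lem:count} give
\[ \mu(T_1)\le8q^{-1/10}\delta_1+O(q^{-7/10})\delta_1. \]
Lemma \ref{lem:T1} bounds the rest of $T$.
\end{proof}

\section{Cosystolic and coboundary expansion}\label{sec:proofs}

\subsection{The top degree}

\begin{theorem}\label{thm:gap}
In setting \textup{(K)}, and in setting \textup{(B)} under the hypotheses of Theorem \ref{thm:building}, let $\phi$ be a periodic, locally optimal cochain with values in an admissible group. If $\delta(\phi)\le\delta_1$, then $\phi$ is a cocycle on $\cB'$.
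\end{theorem}

\begin{proof}
Otherwise $\delta(\phi)>0$. Proposition \ref{prop:lower} and Lemma \ref{lem:amplify} then give $\phi'$ and $\sigma_0$ with $\delta(\phi')\le\delta_1$ and $\mu(T(\phi',\sigma_0))\ge c_0\delta_1/4$. A finite power of an admissible group is admissible. For large $q$ this contradicts Proposition \ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:kms} and \ref{thm:building}]
For a KMS complex we use setting (K). For a finite quotient of $\cB$, recall that the image of $G$ in $\mathbf G_{\rm ad}(F)$ is closed and normal, with Abelian quotient of finite exponent. The deck group is finitely generated, so a subgroup of finite index lies in this image. We use setting (B), with $\Gamma_0$ the preimage of this subgroup in $G$. In both cases a cochain $\phi$ on $X$ lifts to a periodic cochain on $\cB'$, with $\delta(\phi)\le\|d\phi\|$.

If $\|d\phi\|>\delta_1$, then $\dist(\phi,Z^{n-1})\le1\le\|d\phi\|/\delta_1$. Otherwise, repeatedly change $\phi$ on the panels containing a single vertex of $X$, as long as this reduces the number of bad chambers. The process stops after at most $\|d\phi\|\,|X(n)|$ steps. The lift of the final cochain is locally optimal, so it is a cocycle by Theorem \ref{thm:gap}.

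Each step changes at most $q^{O(1)}$ panels. All panels have the same weight, and $|X(n)|\le(q+1)|X(n-1)|$. Hence $\dist(\phi,Z^{n-1})\le q^{O(1)}\|d\phi\|$.
\end{proof}

\subsection{All degrees}

We use the following result from \cite[Section 3]{EK}, stated here with its skeleton expansion hypothesis replaced by the stronger spectral one. For all $n$ and $\varepsilon'>0$ there is $\lambda>0$ with the following property. Let $X$ be an $n$-dimensional one-sided $\lambda$-local spectral expander whose proper links are $\varepsilon'$-coboundary expanders over $\F_2$. Then $h^j_\cs(X;\F_2)$ is bounded below for $j\le n-2$, and the norms of the elements of $Z^j\setminus B^j$ are bounded below for $j\le n-1$. The bounds depend only on $n$, $\varepsilon'$ and the degree of $X$.

\begin{proof}[Proof of Corollary \ref{cor:full}]
The complex $X$ is a one-sided $O(q^{-1/2})$-local spectral expander. This is proved in \cite{GV} for KMS complexes, and follows from \cite{Opp} and the spectra of generalized polygons for quotients of buildings. Its proper links are coboundary expanders with a constant depending only on $\Phi$. For $n=2$ this is Cheeger's inequality. For $n\ge3$ it is proved in \cite{LMM} for buildings, and in \cite[Theorem 1.1]{OV} for KMS complexes of classical type. The result quoted above therefore gives every required bound except the one on $h^{n-1}_\cs$. Since $\F_2$ is admissible, Theorems \ref{thm:kms} and \ref{thm:building} supply it.
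\end{proof}

\subsection{Coboundary expanders covered by a two-dimensional building}

\begin{proof}[Proof of Theorem \ref{thm:cob}]
Following \cite{CL}, we use the congruence subgroup property to find lattices without quotients of order two.

By weak approximation and Krasner's lemma, there is a totally real number field $K$ of even degree with a place $v$ such that $K_v\cong F$, and such that all places above $2$ have residue fields with at least four elements. Take the quaternion algebra over $K$ ramified exactly at the real places. Let $\mathbf H$ be the unitary group of the standard Hermitian form of rank two over it. This group is simply connected of type $C_2$. It is compact at the real places and isomorphic to $\Sp_4$ at all finite places.

Choose a compact open subgroup $\prod_{w\ne v}L_w$ of its finite adelic points away from $v$, with $L_w\cong\Sp_4(\cO_w)$. Fix a place $w_0\ne v$ of odd residue characteristic. Let $L^{(i)}$ be obtained by replacing $L_{w_0}$ with its $i$-th principal congruence subgroup. The groups $\Gamma_i=\mathbf H(K)\cap L^{(i)}$ are cocompact lattices in $\Sp_4(F)$. They form a decreasing sequence of normal subgroups of $\Gamma_1$ with trivial intersection. After discarding finitely many indices, the complexes $X_i=\Gamma_i\backslash\cB$ are finite quotients of $\cB$ whose injectivity radii tend to infinity.

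Consider the congruence kernel of $\mathbf H$ for the set consisting of $v$ and the real places. For groups of type $C_2$ with total rank at least two over this set of places, the kernel is central \cite[Section 9.5]{PR}. The metaplectic kernel is trivial when the set contains a finite place at which the group is isotropic \cite{PrR}. So the congruence kernel is trivial. By strong approximation, the profinite completion of $\Gamma_i$ is $L^{(i)}$.

No factor of $L^{(i)}$ maps continuously onto $\F_2$. Indeed, the factor at $w_0$ is a pro-$l$ group for an odd prime $l$. Every other factor is generated by its root groups. These are pro-$l$ for an odd $l$ when the residue characteristic is odd. When the residue field has at least four elements, they consist of commutators with the torus.

Thus $H^1(X_i;\F_2)=\operatorname{Hom}(\Gamma_i,\F_2)=0$, and Theorem \ref{thm:building} gives
\[ h^1_\cb(X_i;\F_2)=h^1_\cs(X_i;\F_2)\ge q^{-C}. \]
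Since $X_i$ is connected, $h^0_\cb=h^0_\cs$, and this is bounded below by Corollary \ref{cor:full}.
\end{proof}

\end{document}
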